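\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\PD}{\mathrm{PD}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Convergence Groups on the 2-Sphere]{Finitely Presented Torsion-Free Convergence Groups on the 2-Sphere Are Kleinian}
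\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Martin and Skora conjectured that convergence groups on the $2$-sphere come from Kleinian groups. For uniform actions this is Cannon's conjecture, a proof of which appeared recently. In this paper, we treat actions that may be geometrically infinite. Let $G$ be a finitely presented torsion-free group with a non-elementary, orientation-preserving convergence action on $S^2$. We prove that if $G$ is one-ended, then it is the group of a three-dimensional Poincar\'e duality pair and is hyperbolic relative to the boundary tori. Using Cannon's conjecture, we deduce that $G$ is isomorphic to a Kleinian group, whatever its number of ends. We further show that, for finitely generated groups, finite presentability can be replaced by linearity or by local indicability.
\end{abstract}

\section{Introduction}
A Kleinian group, by which we mean a discrete subgroup of $\mathrm{PSL}_2(\mathbb{C})$, acts on the sphere $S^2$ as a convergence group. Gehring and Martin \cite{GM87} introduced convergence groups to isolate the topological content of such actions, and the basic problem is whether anything new appears. On the circle the answer is no, by work of Tukia \cite{Tuk88}, Gabai \cite{Gab92} and Casson--Jungreis \cite{CJ94}. On the sphere, new actions can be obtained by collapsing parts of a domain of discontinuity. Martin and Skora \cite[Conjecture~6.2]{MS89} conjectured that this is all that happens: every convergence group on $S^2$ is \textit{covered} by a discrete group of M\"obius transformations. The algebraic half of their conjecture says that the group is isomorphic to a discrete M\"obius group. The dynamical half asks for a collapsing map between the two actions.

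For uniform actions, the conjecture is Cannon's conjecture, by a theorem of Bowditch \cite{Bow98}. A proof of Cannon's conjecture is given in the recent preprint \cite{OAI26}. Earlier, Markovic \cite{Mar13}, Ha\"issinsky \cite{Hai15} and Hruska--Walsh \cite{HW24} had recognized large classes of hyperbolic and relatively hyperbolic groups with planar boundary as virtually Kleinian. Groves, Manning and Sisto \cite{GMS19} had reduced the toral relative version of Cannon's conjecture to the original one. All of these results concern geometrically finite actions, for which the group is relatively hyperbolic from the outset and the limit set is its boundary \cite{Yam04}.

For a geometrically infinite action, this starting point is lost. For example, the fiber group of a closed fibered hyperbolic $3$-manifold acts minimally on $S^2$, although its own boundary is a circle. A general theory of geometrically infinite actions has emerged only recently. Extending \cite{YY26}, C.~Yang \cite{Yan26} characterized them by the presence of escaping hyperbolic elements. Ding and Zalloum \cite{DZ26} then realized every convergence action on a perfect metrizable compactum on the boundary of a hyperbolic space. That space need not have bounded geometry, and the orbits may be distorted in it. So these theorems leave open which groups can act.

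We prove the algebraic half of the Martin--Skora conjecture for all finitely presented torsion-free groups of orientation-preserving homeomorphisms.

\begin{theorem}\label{main}
Suppose that a finitely presented torsion-free group $G$ admits an orientation-preserving convergence action on $S^2$. Then $G$ is isomorphic to a Kleinian group.
\end{theorem}

Nothing is assumed about the limit set, the parabolic subgroups, or geometric finiteness. By Scott's theorem \cite{Sco73}, a finitely generated Kleinian group is finitely presented. Hence Theorem~\ref{main} is a characterization, which we can state in several ways.

\begin{theorem}\label{equivalences}
Suppose that a finitely generated torsion-free group $G$ admits an orientation-preserving convergence action on $S^2$. The following are equivalent:
\begin{itemize}
\item[(1)] $G$ is isomorphic to a Kleinian group.
\item[(2)] $G$ is finitely presented.
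\item[(3)] $G$ is of type $\FP_2$ over $\Q$.
\item[(4)] $G$ is linear over $\mathbb{C}$.
\item[(5)] $G$ is virtually locally indicable.
\end{itemize}
\end{theorem}

\begin{corollary}\label{virtual}
Suppose that a finitely generated group $G$ admits a convergence action on $S^2$ or on the Sierpi\'nski carpet. If $G$ is linear over $\mathbb{C}$, or if $G$ is finitely presented and virtually torsion-free, then a finite-index subgroup of $G$ is isomorphic to a Kleinian group.
\end{corollary}

These statements contain Cannon's conjecture for torsion-free groups, and their proofs use \cite{OAI26}. Our contribution is the following theorem, which does not use \cite{OAI26}. It extracts a geometrically finite action on a sphere from an action that need not be geometrically finite.

\begin{theorem}\label{structure}
Suppose that a one-ended torsion-free group $G$ of type $\FP_2$ over $\Q$ admits a non-elementary, orientation-preserving convergence action on $S^2$. Then there is a finite, possibly empty, family $\cH$ of closed orientable surface subgroups of $G$ with the following properties.
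\begin{itemize}
\item[(1)] $(G,\cH)$ is an orientable $\PD(3)$ pair.
\item[(2)] $G$ is hyperbolic relative to the family $\cP$ of those members of $\cH$ that are isomorphic to $\Z^2$.
\item[(3)] $G$ embeds in a torsion-free group $G^*$ such that $(G^*,\cP)$ is a relatively hyperbolic orientable $\PD(3)$ pair with Bowditch boundary $S^2$.
\end{itemize}
\end{theorem}

The closest precedent for (1) is a theorem of Kapovich and Kleiner \cite{KK05}. They found such a pair for a $2$-dimensional duality group acting on a coarse $\PD(3)$ space, and we follow them in taking $\cH$ to consist of stabilizers of deep complementary components of an orbit. Their theory requires bounded geometry. The complex available to us may be infinite-dimensional, and $G$ is not even known in advance to have finite cohomological dimension. We bound the rational dimension using a version of Gromov's flow space \cite{Gro87}. Uniform estimates are then replaced by the fact that $H^2(G;-)$ commutes with direct sums.

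For (2), we push a filling inequality from the ambient space down to the group, in the spirit of Gersten \cite{Ger96}. The tori are handled by weighting each cell according to its distance from the orbit. Part (3) is obtained by closing up the boundary, a device used in \cite{KK00, Hai15}. Conditions (4) and (5) of Theorem~\ref{equivalences} are treated by combining duality with an argument of Jaikin-Zapirain and Linton \cite{JZL25}.

We do not prove the dynamical half of the conjecture. We also do not know whether a finitely generated convergence group on $S^2$ must be finitely presented, or virtually torsion-free.

\subsection*{Structure of the paper}
Section~\ref{sec:background} states the results that we quote.
In Section~\ref{sec:model}, we attach a locally finite hyperbolic complex to the action and prove the weighted filling inequality.
In Section~\ref{sec:duality}, we establish Poincar\'e duality and find the surface subgroups.
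In Section~\ref{sec:relhyp}, we prove Theorem~\ref{structure}, and in Section~\ref{sec:kleinian} we derive Theorem~\ref{main}.
Section~\ref{sec:fg} contains the proofs of Theorem~\ref{equivalences} and Corollary~\ref{virtual}.

\section{Convergence Groups and Duality Pairs}\label{sec:background}
In this section, we fix terminology and record the theorems on which the proof depends.

\subsection{Convergence actions}
An action of $G$ on $S^2$ by homeomorphisms is a \textit{convergence action} if $G$ acts properly on the space of distinct triples. We write $\Lambda H$ for the limit set of a subgroup $H$, and call $H$ \textit{elementary} if $\#\Lambda H\le 2$. The following facts are standard \cite{Tuk94, Tuk98}.

\begin{lemma}\label{tukia}
Let $G$ be torsion-free, with a convergence action on $S^2$.
\begin{itemize}
\item[(1)] $G$ acts freely and properly on $S^2\setminus\Lambda G$.
\item[(2)] If $\#\Lambda G=2$, then $G\cong\Z$. If $\#\Lambda G>2$, then $G$ contains a non-abelian free group.
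\item[(3)] If $\Lambda H=\{\xi\}$ for some $H\le G$, then $\xi$ is not a conical point of $G$, and its stabilizer has limit set $\{\xi\}$.
\end{itemize}
\end{lemma}

In particular, a subgroup $H\cong\Z^2$ has a single limit point $\xi$. It acts cocompactly on $S^2\setminus\{\xi\}$, since a surface with fundamental group $\Z^2$ is a torus.

\begin{theorem}[{\cite[Theorem~1.2]{DZ26}}]\label{DZ}
Suppose that $G$ admits a convergence action on a perfect compact metrizable space $M$. Then $G$ has a metrically proper isometric action on a geodesic hyperbolic space whose boundary is equivariantly homeomorphic to $M$.
\end{theorem}

\subsection{Duality pairs}
The letter $R$ always denotes $\Z$ or $\Q$. We pass between left and right $RG$-modules by $g\mapsto g^{-1}$. For a finite non-empty family $\cH=(H_i)$ of subgroups, put
$$\Delta_R=\ker\Big(\bigoplus_i R[G/H_i]\to R\Big).$$
The relative groups are $H_{k}(G,\cH;A)=\mathrm{Tor}_{k-1}^{RG}(\Delta_R,A)$ and $H^{k}(G,\cH;A)=\mathrm{Ext}^{k-1}_{RG}(\Delta_R,A)$.

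\begin{definition}
The pair $(G,\cH)$ is an \textit{orientable $\PD(3)$ pair over $R$} if cap product with some $e\in H_3(G,\cH;R)$ gives isomorphisms
$$H^k(G;A)\cong H_{3-k}(G,\cH;A),\qquad H^k(G,\cH;A)\cong H_{3-k}(G;A)$$
for all $k$ and all $RG$-modules $A$. For empty $\cH$, we mean that $G$ is an orientable $\PD(3)$ group. If no ring is named, then $R=\Z$.
\end{definition}

For such a pair, the long exact sequence gives $2\chi(G)=\sum_i\chi(H_i)$. The next lemma is due to Bieri and Eckmann \cite[Theorems~4.2 and~6.2]{BE78}. We recall their argument because we also need it over $\Q$.

\begin{lemma}\label{BE}
Suppose that $R$ has a resolution $F$ of length $2$ by finitely generated projective $RG$-modules, that $H^k(G;RG)=0$ for $k=0,1$, and that $H^2(G;RG)\cong\Delta_R$. Then $(G,\cH)$ is an orientable $\PD(3)$ pair over $R$, and each $H_i$ is an orientable $\PD(2)$ group over $R$.
\end{lemma}
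\begin{proof}
The dual complex $F^*$ is a projective resolution of $\Delta_R$. The identity of $F$ defines a class $e\in H_2(F^*\otimes_{RG}F)=H_3(G,\cH;R)$. The two cap products with $e$ are induced by the isomorphisms $\Hom_G(F,A)\cong F^*\otimes_{RG}A$ and $\Hom_G(F^*,A)\cong F\otimes_{RG}A$. This proves the first assertion.

Now compare the two long exact sequences of the pair. By the five lemma, cap product with the $i$-th component of $\partial e$ is an isomorphism $H^k(H_i;A)\to H_{2-k}(H_i;A)$ for every $RG$-module $A$. Every $RH_i$-module is a direct summand of the restriction of its induced module, so the same holds for all $RH_i$-modules.
\end{proof}

\begin{theorem}[\cite{Bow04, EM82}]\label{surface}
A torsion-free orientable $\PD(2)$ group over $\Q$ is the fundamental group of a closed orientable surface of positive genus.
\end{theorem}

Here \cite{Bow04} shows that the group is virtually a surface group, and \cite{EM82} removes the word ``virtually''.

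\subsection{Relatively hyperbolic groups}
We use the following homological criterion. The norm $|w|$ of an integral chain $w$ is the sum of the absolute values of its coefficients.

\begin{theorem}[{\cite[Theorem~1.10]{MP16}}]\label{MP}
Let $G$ act cocompactly, with finite edge stabilizers, on a connected combinatorial $2$-complex. Suppose that there is a constant $c$ such that every edge loop of length $\ell$ bounds an integral $2$-chain $w$ with $|w|\le c\ell$. Then $G$ is hyperbolic relative to a set of representatives of the conjugacy classes of infinite vertex stabilizers.
\end{theorem}

In the last two statements, $G$ is a non-abelian torsion-free group that is hyperbolic relative to a finite, possibly empty, family $\cP$ of subgroups isomorphic to $\Z^2$.

\begin{theorem}[\cite{BM91, Bes96, TW20, MW20}]\label{sphere}
If $(G,\cP)$ is a $\PD(3)$ pair, then its Bowditch boundary is homeomorphic to $S^2$.
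\end{theorem}

\begin{theorem}[\cite{OAI26, GMS19}]\label{cannon}
If the Bowditch boundary of $(G,\cP)$ is homeomorphic to $S^2$, then $G$ is isomorphic to a discrete subgroup of $\mathrm{Isom}(\mathbb{H}^3)$.
\end{theorem}

For empty $\cP$, Theorem~\ref{cannon} is Cannon's conjecture \cite{OAI26}. The general case follows from that one by \cite{GMS19}.

\section{Hyperbolic Models}\label{sec:model}
For the rest of the paper, $G$ is a torsion-free group with an orientation-preserving convergence action on $S^2$. In this section, we construct a complex that plays the role of $\mathbb{H}^3$.

\subsection{Construction}
\begin{definition}
A \textit{model} for $G$ is a locally finite contractible simplicial complex $Y$ with a free simplicial $G$-action such that:
\begin{itemize}
\item[(M1)] The $1$-skeleton is hyperbolic, and its boundary is equivariantly homeomorphic to $S^2$.
\item[(M2)] For each $k$ there is $A(k)$ such that every edge loop of length at most $k$ bounds a sum of at most $A(k)$ oriented triangles, all contained in the $A(k)$-neighborhood of the loop.
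\item[(M3)] $H^j_c(Y;\Z)=0$ for $j\ne 3$, and $H^3_c(Y;\Z)$ is the trivial module $\Z$.
\end{itemize}
\end{definition}

No bound on the valence or the dimension is required. Note that a model for $G$ is also a model for each subgroup of $G$.

\begin{proposition}
The group $G$ has a model.
\end{proposition}
\begin{proof}
\textit{Step 1: a locally finite graph.}
Let $X$ be given by Theorem~\ref{DZ}. There is $\kappa$ such that any two distinct points of $\partial X$ are joined by a $(1,\kappa)$-quasi-geodesic line. The union $X_0$ of all such lines is $G$-invariant and quasiconvex.

We claim that, for some $r$, every bounded subset of $X_0$ is covered by finitely many balls of radius $r$. Let $\{x_i\}$ be a bounded sequence, with $x_i$ on a line from $a_i$ to $b_i$. As $\partial X$ is compact, we may assume that $a_i\to a$ and $b_i\to b$. The Gromov products of $a_i$ and $b_i$ are bounded, so $a\ne b$. For large $i$, the point $x_i$ lies within $r_0$ of a fixed line from $a$ to $b$, where $r_0$ depends only on $X$ and $\kappa$. Hence infinitely many $x_i$ lie in a single ball of radius $r_0+\kappa+1$. The claim follows for any $r>2(r_0+\kappa+1)$.

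Let $V$ be the union of a maximal family of orbits in $X_0$ at pairwise distance greater than $2r$. Then $V$ is coarsely dense in $X_0$. By the claim and the properness of the action, bounded subsets of $V$ are finite. Join two points of $V$ whenever their distance is below a large fixed constant. The resulting graph $\Gamma$ is connected, locally finite, and quasi-isometric to $X_0$. Hence it is hyperbolic with boundary $S^2$. Since $G$ is torsion-free, no non-trivial element preserves a non-empty finite subset of $V$.

\textit{Step 2: the Rips complex.}
Let $\delta\ge1$ be an integer hyperbolicity constant for $\Gamma$, and put $d=100\delta$. Let $Y$ be the complex whose simplices are the subsets of $V$ of diameter at most $d$ in $\Gamma$. Then (M1) holds.

Write $|x|$ for the distance in $\Gamma$ from a base vertex $o$. If $|x|\ge d/2$, let $x'$ be the vertex at distance $d/2$ from $x$ on a geodesic $[o,x]$. The four-point inequality gives Rips's observation:
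\begin{equation}\label{rips}
|y|\le |x|\ \text{ and }\ d_\Gamma(x,y)\le d\quad\Longrightarrow\quad d_\Gamma(x',y)\le d .
\end{equation}
Repeatedly replacing a farthest vertex $x$ by $x'$ moves any finite subcomplex into a simplex. Hence $Y$ is contractible; see \cite[III.$\Gamma$.3.23]{BH99}. For a loop of length at most $k$ through the base vertex, this takes at most $2k^2$ moves, each using at most two triangles. As the base vertex is arbitrary, (M2) follows.

\textit{Step 3: cohomology with compact supports.}
For cocompact actions, (M3) is due to Bestvina and Mess \cite{BM91}. We check that local finiteness is enough. Let $(x|y)$ be the Gromov product at $o$ on the compact space $V\cup S^2$. Consider the following complexes:
\begin{itemize}
\item $Y_m$ is the full subcomplex of $Y$ on the vertices with $|x|\ge m$.
\item $Q_m$ has as simplices the finite sets $\sigma\subset V\cup S^2$ such that $(x|y)\ge m$ for all $x,y\in\sigma$, including $x=y$.
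\item $B_m$ is the full subcomplex of $Q_m$ on the points of $S^2$.
\end{itemize}
Then $H^j_c(Y)=\varinjlim\tilde H^{j-1}(Y_m)$, while $\varinjlim\tilde H^*(B_m)$ is the reduced Alexander--Spanier cohomology of $S^2$. We show that the inclusions $Y_{m+d}\subset Q_m\supset B_m$ induce isomorphisms of the direct limits. These are equivariant, because moving $o$ only shifts the indices by a bounded amount. Since $G$ preserves orientation, (M3) will follow.

Given $m$, compactness provides $m'\ge m+d$ such that every $x\in V$ with $|x|\ge m'$ has a point $q(x)\in S^2$ with $(x|q(x))\ge m+d$. Put $q(x)=x$ on $S^2$. Then $q\colon Q_{m'}\to B_m$ is simplicial, restricts to the inclusion on $B_{m'}$, and is contiguous in $Q_m$ to the inclusion. This deals with $B_m$.

For a vertex $x$ of $Q_{m+d}$, let $p(x)$ be the vertex at distance $m$ from $o$ on a geodesic from $o$ to $x$. Then $p\colon Q_{m+d}\to Y_m$ is simplicial and is contiguous in $Q_{m-d}$ to the inclusion. It remains to show that its restriction to $Y_{m+2d}$ is homotopic in $Y_m$ to the inclusion.

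For a simplex $\sigma$ of $Y_{m+2d}$, let $T(\sigma)$ be the full subcomplex of $Y_m$ on the vertices lying on geodesics from $o$ to vertices of $\sigma$. It is finite and contains both $\sigma$ and $p(\sigma)$. By \eqref{rips}, we may delete its vertices with $|x|\ge m+d/2$, in decreasing order of $|x|$, without changing its homotopy type. The geodesics involved fellow-travel up to time $m+d$, so the remaining vertices span a simplex. Thus $T$ is a contractible carrier for both maps, and they are homotopic.
\end{proof}

\subsection{Depth}
Fix a model $Y$ and a vertex $o$. From now on, distances and geodesics refer to the $1$-skeleton of $Y$.

\begin{definition}
The \textit{depth} of a vertex $v$ is $h(v)=d_Y(v,Go)$. The depth of a simplex is the least depth of its vertices. For $n\ge1$, let $K_n$ and $U_n$ be the full subcomplexes on the vertices with $h\le n$ and $h\ge n$, respectively.

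A component $C$ of $U_n$ is \textit{deep} if $h$ is unbounded on $C$, and \textit{shallow} otherwise. We write $H_C$ for its stabilizer and put $S_C=C\cap K_n$. The $G$-set of deep components of $U_n$ is denoted by $\cE_n$.
\end{definition}

We have $Y=K_n\cup U_n$, and $K_n$ has finitely many orbits of simplices.

\begin{remark}
Two points of $S^2$ are close in the orbit uniform metric of \cite{Yan26} exactly when the geodesics joining them stay at large depth. So the escaping hyperbolic elements of \cite{Yan26} are those whose axes eventually avoid each $K_n$.
\end{remark}

\begin{lemma}\label{components}
Let $n\ge 1$ and let $C$ be a component of $U_n$.
\begin{itemize}
\item[(1)] $S_C$ is non-empty and $H_C$-cocompact. There are finitely many orbits of components, so $h$ is bounded on the union of the shallow ones.
\item[(2)] If $C$ is deep, it contains a geodesic ray $\rho$ with $h(\rho(t))=n+t$ for all integers $t\ge0$.
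\item[(3)] If $K_n$ is connected, then so is $S_C$.
\item[(4)] If $C$ is deep and $G$ is infinite, then $H_C$ is infinite.
\end{itemize}
\end{lemma}
\begin{proof}
(1) A shortest path from a vertex of $C$ to $Go$ stays in $C$ until it reaches $S_C$. The rest follows because $K_n/G$ is finite and distinct components are disjoint.

(2) Take the paths just described from vertices of larger and larger depth to $S_C$, and reverse them. Translate their initial vertices into a finite set by $H_C$. By local finiteness, a subsequence converges to the required ray.

(3) The union $W$ of $K_n$ with the other components of $U_n$ is connected. We have $W\cup C=Y$ and $W\cap C=S_C$. Since $H_1(Y)=0$, the Mayer--Vietoris sequence shows that $S_C$ is connected.

(4) Otherwise $S_C$ is finite, and it separates infinitely many vertices of $C$ from the infinite set $Go$. This contradicts $H^1_c(Y)=0$.
\end{proof}

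\subsection{A weighted filling inequality}
Given $0<\lambda<1$, assign to each simplex $\sigma$ the weight $\lambda^{h(\sigma)}$. Let $\|w\|$ be the weighted $\ell^1$-norm of a chain $w$. For an edge path $z$, let $\|z\|$ be the sum of the weights of its edges, counted with multiplicity.

\begin{lemma}\label{filling}
There are $\lambda<1$ and $c>0$ such that every edge loop $z$ in $Y$ bounds an integral $2$-chain $w$ with $\|w\|\le c\|z\|$.
\end{lemma}
\begin{proof}
By hyperbolicity, there is $k$ such that every non-constant edge loop has a non-geodesic subpath of length $j\le k$; see \cite[III.H.1.13--1.14]{BH99}. Choose $\lambda<1$ such that $j\lambda^k-(j-1)\lambda^{-k}\ge\frac12$ for $1\le j\le k$, and put $A=A(2k)$.

Replace such a subpath, starting at a vertex $v$, by a geodesic with the same endpoints. The old edges have depth at most $h(v)+k$. There are at most $j-1$ new edges, and they have depth at least $h(v)-k$. Hence $\|z\|$ drops by at least $\frac12\lambda^{h(v)}$. By (M2), the old and new loops differ by the boundary of a chain of weighted norm at most $A\lambda^{h(v)-k-A}$. Each replacement shortens the loop, so the process ends with a constant loop. The lemma follows with $c=2A\lambda^{-k-A}$.
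\end{proof}

\section{Poincar\'e Duality}\label{sec:duality}
In this section, we turn (M3) into a duality theorem for $G$ and use it to identify the groups $H_C$.

\subsection{The flow space}
We first bound the cohomological dimension. The space used below is a variant of Gromov's geodesic flow \cite{Gro87}, and in our setting it is a manifold.

\begin{proposition}\label{finitecd}
We have $\cd_\Q G\le 5$.
\end{proposition}
\begin{proof}
Let $\Theta=\{(a,b)\in S^2\times S^2: a\ne b\}$. For a vertex $v$, the pairs joined by a geodesic through $v$ form a compact subset of $\Theta$. For all pairs in some neighborhood of this subset, every geodesic passes within $r$ of $v$, where $r$ depends only on the hyperbolicity constant. As $G$ acts freely on vertices, we can therefore choose continuous symmetric functions $\omega_v\colon\Theta\to[0,1]$ such that:
\begin{itemize}
\item $\omega_{gv}(ga,gb)=\omega_v(a,b)$;
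\item $\omega_v(a,b)=1$ if $v$ lies on a geodesic from $a$ to $b$;
\item $\omega_v(a,b)=0$ unless $v$ is within $r$ of every such geodesic.
\end{itemize}

A \textit{cut} for $(a,b)$ is a set $Z$ of vertices that contains all vertices near $b$ and no vertex near $a$. Let $\cF$ be the set of quadruples $(a,b,Z,s)$, with $Z$ a cut for $(a,b)$ and $s\in\mathbb{R}$, where $(a,b,Z,s)$ is identified with $(a,b,Z',s')$ whenever
\begin{equation}\label{transition}
s-s'=\sum_v\omega_v(a,b)\big(1_{Z'}(v)-1_Z(v)\big).
\end{equation}
A cut for $(a,b)$ is also a cut for all nearby pairs. The symmetric difference of $Z$ and $Z'$ accumulates neither at $a$ nor at $b$, so near $(a,b)$ only a fixed finite set of vertices contributes to \eqref{transition}. Hence \eqref{transition} defines continuous transition functions, and $\cF$ is a principal $\mathbb{R}$-bundle over $\Theta$. In particular, $\cF$ is a $5$-manifold homotopy equivalent to $S^2$. The group acts by $g(a,b,Z,s)=(ga,gb,gZ,s)$.

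We claim that this action is proper. Suppose that $x_i\to x$ and $g_ix_i\to y$ in $\cF$, with the $g_i$ distinct. For large $i$, write
$$x_i=(a_i,b_i,Z,s_i),\qquad g_ix_i=(g_ia_i,g_ib_i,Z',s_i'),$$
with fixed cuts $Z,Z'$ and bounded $s_i,s_i'$. A geodesic $\ell_i$ from $a_i$ to $b_i$ passes within bounded distance of both $o$ and $g_i^{-1}o$. On the $r$-neighborhood of $\ell_i$, and outside a ball of fixed radius about $o$, the set $Z$ is exactly the side of $o$ facing $b_i$. The same holds for $g_i^{-1}Z'$ and $g_i^{-1}o$. The two balls contain a bounded number of vertices. So, with boundedly many exceptions, the non-zero terms of
$$s_i-s_i'=\sum_v\omega_v(a_i,b_i)\big(1_{g_i^{-1}Z'}(v)-1_Z(v)\big)$$
all have the same sign. Each vertex of $\ell_i$ between the two balls contributes a term of absolute value $1$. Since $d_Y(o,g_i^{-1}o)\to\infty$, we get $|s_i-s_i'|\to\infty$, a contradiction.

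As $G$ is torsion-free, it acts freely, and $\cF/G$ is a $5$-manifold. Hence the singular chain complex $C_*(\cF;\Q)$ consists of free $\Q G$-modules, and $\Hom_G(C_*(\cF;\Q),A)$ has no cohomology above degree $5$ for any module $A$.

The involution $(a,b,Z,s)\mapsto(b,a,Z^c,-s)$ commutes with $G$. It acts by $-1$ on $H_2(\cF;\Q)$, because it covers the antipodal map of the deformation retract $\{(a,-a)\}$ of $\Theta$. The chains invariant under this involution therefore form a direct summand of $C_*(\cF;\Q)$ whose only homology is $\Q$ in degree $0$. This summand is a projective resolution of $\Q$. Thus $H^j(G;A)=0$ for $j>5$.
\end{proof}

\subsection{Duality in the model}
Let $D=C^*_c(Y;R)$ be the complex of finitely supported simplicial cochains. It consists of free $RG$-modules, with one generator for each orbit of simplices. For an $RG$-module $A$, put
$$\mathcal{C}_j(A)=\Hom_G(D^j,A).$$
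This is the complex of locally finite chains of $Y/G$ with coefficients in $A$.

\begin{proposition}\label{duality}
Suppose that $\cd_RG<\infty$. Then there are isomorphisms, natural in $A$,
$$H_j(\mathcal{C}(A))\cong H^{3-j}(G;A),\qquad H^j(A\otimes_{RG}D)\cong H_{3-j}(G;A).$$
If moreover $Y/G$ is infinite, then $\cd_RG\le2$.
\end{proposition}
\begin{proof}
Take a free resolution $F$ of $R$, and place $F_j$ in cohomological degree $3-j$. By (M3), there is a chain map $F\to D$ inducing an isomorphism on cohomology. Its mapping cone is an exact complex of free modules. Each module of cycles in the cone is a $k$-th syzygy for every $k$. It is therefore projective, because $RG$ has finite global dimension. So the cone is contractible and $F\to D$ is a homotopy equivalence. This gives both isomorphisms.

In particular, $H^j(G;A)=0$ for $j>3$. If $Y/G$ is infinite, then its $1$-skeleton is an infinite, connected, locally finite graph. Its vertices can be pushed to infinity along a locally finite family of rays. Hence $H^3(G;A)=H_0(\mathcal{C}(A))=0$.
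\end{proof}

Call a possibly infinite chain in $Y$ \textit{$G$-finite} if its support meets each orbit of simplices in a finite set. Equivalently, only finitely many of its simplices lie in each $K_n$. Sending $z$ to the map $f\mapsto\sum_g\langle f,gz\rangle g$ identifies the $G$-finite chains equivariantly with $\mathcal{C}(RG)$. By naturality, $H^2(G;RG)$ is thus the module of $G$-finite $1$-cycles modulo boundaries of $G$-finite $2$-chains.

\begin{proposition}\label{dualizing}
Suppose that $\cd_RG<\infty$, that $G$ is of type $\FP_2$ over $R$, and that $Y/G$ is infinite. Then, for all sufficiently large $n$, there is an isomorphism of $RG$-modules
$$H^2(G;RG)\cong\ker(R[\cE_n]\to R).$$
\end{proposition}
\begin{proof}
\textit{Claim}: for large $n$, every $G$-finite $1$-cycle supported in $U_n$ is trivial in $H_1(\mathcal{C}(RG))$.

Otherwise, choose for each $i\ge1$ a non-trivial cycle $z_i$ supported in $U_i$. An orbit of edges lies in only finitely many $U_i$. Hence the sequence $(z_i)$ is a cycle in $\mathcal{C}_1(\bigoplus_i RG)$. By Proposition~\ref{duality}, it defines a class in $H^2(G;\bigoplus_i RG)$ all of whose coordinate projections are non-zero. On the other hand, $R$ has a free resolution with $F_2$ finitely generated, and a cocycle $F_2\to\bigoplus_iRG$ has only finitely many non-zero coordinates. This contradiction proves the claim.

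Fix such an $n$. For a component $C$ of $U_n$, let $1_C$ be the indicator function of its vertex set. Define the \textit{flux} of a $G$-finite $1$-cycle by
$$\Phi(z)=\sum_C\langle\delta 1_C,z\rangle\, C,$$
where $\delta$ now denotes the coboundary. The cochains $\delta1_C$ are supported on edges from depth $n-1$ to depth $n$. These edges, and the triangles containing them, lie in $K_n$. So the sum is finite, and $\Phi$ vanishes on boundaries of $G$-finite chains. It is clearly equivariant.

If a $0$-cochain $f$ is supported at bounded depth, then $\langle\delta f,z\rangle=\langle f,\partial z\rangle=0$. Apply this to $f=1_C$ with $C$ shallow, and to $f=1-\sum_C1_C$. It follows that $\Phi$ takes values in $\ker(R[\cE_n]\to R)$.

Given $C,C'\in\cE_n$, join the rays of Lemma~\ref{components}(2) by a finite path. This gives a $G$-finite cycle with flux $C'-C$. Hence $\Phi$ is surjective.

Finally, suppose that $\Phi(z)=0$. Write $z=z'+z''$, where $z''$ is the part of $z$ in $U_n$ and $z'$ is finite. Then $\partial z''=-\partial z'$ is a finite $0$-chain in $U_n$. The sum of its coefficients over any component $C$ is $-\langle\delta1_C,z\rangle=0$. So $\partial z''=\partial y$ for a finite chain $y$ in $U_n$. In the decomposition $z=(z'+y)+(z''-y)$, the first cycle is trivial because $Y$ is contractible, and the second is trivial by the claim. Hence $\Phi$ is injective.
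\end{proof}

Let $\cH_n$ be the family of stabilizers $H_C$, where $C$ runs over representatives of the finitely many orbits in $\cE_n$.

\begin{corollary}\label{pair}
Under the hypotheses of Proposition~\ref{dualizing}, suppose also that $G$ is one-ended. For all sufficiently large $n$, the pair $(G,\cH_n)$ is an orientable $\PD(3)$ pair over $R$, and each member of $\cH_n$ is a closed orientable surface group.
\end{corollary}
\begin{proof}
By Proposition~\ref{duality}, $\cd_RG\le2$. Together with $\FP_2$, this gives a resolution as in Lemma~\ref{BE}. Since $G$ is one-ended, $H^0(G;RG)=H^1(G;RG)=0$. Now apply Proposition~\ref{dualizing}, Lemma~\ref{BE} and Theorem~\ref{surface}.
\end{proof}

\section{Relative Hyperbolicity}\label{sec:relhyp}
In this section, $G$ satisfies the hypotheses of Theorem~\ref{structure}. Until Subsection~\ref{subsec:structure}, we also assume that $Y/G$ is infinite.

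By Proposition~\ref{finitecd}, Corollary~\ref{pair} applies with $R=\Q$. Since $G$ is finitely generated, $K_n$ is connected for large $n$. Fix any $n$ large enough for both statements. Let $K$ be the union of $K_n$ with the shallow components of $U_n$. By Lemma~\ref{components}, $K$ is connected and $G$-cocompact, and
$$Y=K\cup\bigsqcup_{C\in\cE_n}C,\qquad K\cap C=S_C .$$
Each $S_C$ is connected, and the surface group $H_C$ acts on it cocompactly. We call $C\in\cE_n$ \textit{toral} if $H_C\cong\Z^2$.

\subsection{Toral components}
We first show that toral components behave like horoballs.

\begin{lemma}\label{toral}
Let $C$ be toral, and let $\xi_C$ be the limit point of $H_C$.
\begin{itemize}
\item[(1)] The only accumulation point of $C$ in $S^2$ is $\xi_C$.
\item[(2)] There is $c_0$, independent of $C$, such that any two vertices of $S_C$ are joined by an edge path $y$ in $C$ with $\|y\|\le c_0$.
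\end{itemize}
\end{lemma}
\begin{proof}
(1) As $S_C$ is $H_C$-cocompact, it accumulates only at $\xi_C$. Let $\eta\ne\xi_C$. A geodesic between two vertices close enough to $\eta$ stays close to $\eta$, and so misses $S_C$. Every path from a vertex of $C$ to a vertex outside $C$ meets $S_C$. Hence either all vertices near $\eta$ belong to $C$, or none do.

The accumulation set of $C$ is therefore open and closed in the connected space $S^2\setminus\{\xi_C\}$. The orbit $Go$ is disjoint from $C$. Since $G$ is non-elementary, $Go$ accumulates at some point other than $\xi_C$, and $C$ does not accumulate there. This proves (1).

(2) Let $\rho$ be the ray of Lemma~\ref{components}(2). Each vertex of $S_C$ is joined to $H_C\rho(0)$ by a path in $S_C$ of bounded length. So it suffices to join $\rho(0)$ to $g\rho(0)$ for $g\in H_C$.

By (1), both $\rho$ and $g\rho$ converge to $\xi_C$. They thus come within a distance $r_1$ of each other at arbitrarily large depth, where $r_1$ depends only on $Y$. At depth greater than $n+r_1$, a connecting path of length at most $r_1$ lies in $U_n$, hence in $C$. Go up along $\rho$, across this path, and down along $g\rho$. The weighted length is at most $r_1+2\sum_{t\ge0}\lambda^t$. The bound is uniform because $\cE_n/G$ is finite.
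\end{proof}

\subsection{Filling loops in the core}
Let $\cP_n\subset\cH_n$ be the subfamily corresponding to the toral components.

\begin{proposition}\label{relhyp}
The group $G$ is hyperbolic relative to $\cP_n$.
\end{proposition}
\begin{proof}
For each $C\in\cE_n$, we enlarge the $1$-skeleton of $S_C$ to a $2$-complex $\hat S_C$. If $C$ is toral, we take the cone on it, with apex $v_C$. Otherwise $H_C$ is a hyperbolic group, so the $1$-skeleton of $S_C$ is a hyperbolic graph. In this case we attach a $2$-cell along each circuit of length at most a large fixed constant. In both cases, every integral $1$-cycle $s$ in $\hat S_C$ bounds an integral chain in $\hat S_C$ of norm at most $c_1|s|$, with $c_1$ independent of $C$. This is clear for a cone, and is the linear isoperimetric inequality in the second case \cite[Proposition~3.1]{Bow12}.

Let $L$ be the union of the $2$-skeleton of $K$ with all the $\hat S_C$. Then $L$ is connected and $G$-cocompact, and its edge stabilizers are trivial. The only vertices with non-trivial stabilizer are the $v_C$. By Theorem~\ref{MP}, it suffices to fill edge loops in $L$ linearly.

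Let $z$ be an edge loop in $L$ of length $\ell$. As a chain, write $z=z_0+\sum_Cx_C$, where $z_0$ lies in $K$ and $x_C$ consists of the edges at $v_C$. (For non-toral $C$, put $x_C=0$.) Replace each passage of $z$ through an apex $v_C$ by a path in $C$ given by Lemma~\ref{toral}(2). We obtain a loop
$$z'=z_0+\sum_Cy_C$$
in $Y$, with $y_C$ supported in $C$ and $\|z'\|\le(1+c_0)\ell$.

By Lemma~\ref{filling}, $z'=\partial w$ with $\|w\|\le c(1+c_0)\ell$. Write $w=w_0+\sum_Cw_C$, where $w_0$ is the part in $K$ and $w_C$ is supported in $C$. Depth is bounded on $K$, so $|w_0|\le c_2\ell$ for a constant $c_2$. We have
$$z_0-\partial w_0=\sum_Cs_C,\qquad\text{where } s_C=\partial w_C-y_C .$$
The left side is supported in $K$, and the components $C$ are disjoint. Hence each $s_C$ is supported in $K\cap C=S_C$. It follows that
$$z-\partial w_0=\sum_C(s_C+x_C)$$
is a cycle in the disjoint union of the $\hat S_C$, of norm at most $(1+3c_2)\ell$. Each summand is then a cycle, and we fill it in $\hat S_C$. Altogether, $z$ bounds a chain in $L$ of norm at most $\big(c_2+c_1(1+3c_2)\big)\ell$.
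\end{proof}

\subsection{Proof of Theorem~\ref{structure}}\label{subsec:structure}
Suppose first that $Y/G$ is finite. Then $G$ is hyperbolic with boundary $S^2$, and it is an orientable $\PD(3)$ group by (M3). We take $\cH=\varnothing$ and $G^*=G$. From now on, suppose that $Y/G$ is infinite.

\medskip
\noindent\textit{Parts (1) and (2).}
By Proposition~\ref{relhyp}, $G$ is hyperbolic relative to finitely many copies of $\Z^2$. A torsion-free relatively hyperbolic group has a finite classifying space whenever its peripheral subgroups do \cite{Dah03a}. So $\cd_\Z G<\infty$ and $G$ is of type $\FP_2$ over $\Z$. Corollary~\ref{pair} now applies with $R=\Z$. Proposition~\ref{relhyp} holds for every large $n$, so $\cH=\cH_n$ satisfies both (1) and (2) when $n$ is large.

\medskip
\noindent\textit{Part (3).}
Let $H_1,\dots,H_k$ be the members of $\cH$ of genus at least $2$. For each $i$, choose a compact orientable hyperbolic $3$-manifold with connected totally geodesic boundary of the same genus. Such manifolds exist in every genus at least $2$; see \cite{PZ96}. Let $B_i$ be its fundamental group, and identify the boundary subgroup with $H_i$. Put
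$$G_0=G,\qquad G_i=G_{i-1}*_{H_i}B_i,\qquad G^*=G_k .$$
The group $G^*$ is torsion-free and contains $G$.

Amalgamating two orientable $\PD(3)$ pairs along a boundary subgroup gives an orientable $\PD(3)$ pair with the remaining boundary subgroups \cite[Theorem~8.1]{BE78}. Hence $(G^*,\cP)$ is an orientable $\PD(3)$ pair.

The subgroup $H_i$ is quasiconvex and malnormal in the hyperbolic group $B_i$, so $B_i$ is hyperbolic relative to $H_i$ \cite[Theorem~7.11]{Bow12}. If a group $B$ is hyperbolic relative to $H$, and $H$ embeds in a finitely generated group $A$, then $A*_HB$ is hyperbolic relative to $A$ \cite[Theorem~0.1(2)]{Dah03b}. So $G_i$ is hyperbolic relative to $G_{i-1}$. Relative hyperbolicity is transitive \cite[Corollary~1.14]{DS05}. By induction, $G^*$ is hyperbolic relative to $\cP$. Its Bowditch boundary is $S^2$ by Theorem~\ref{sphere}. \qed

\section{Kleinian Realization}\label{sec:kleinian}
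In this section, we prove Theorem~\ref{main}. The following lemma is the only place where Cannon's conjecture is used.

\begin{lemma}\label{oneended}
A group $G$ as in Theorem~\ref{structure} is isomorphic to a Kleinian group.
\end{lemma}
\begin{proof}
By Theorem~\ref{cannon}, we may regard $G^*$ as a discrete subgroup of $\mathrm{Isom}(\mathbb{H}^3)$. It is non-elementary and $\chi(G^*)=0$, so $\mathbb{H}^3/G^*$ has finite volume. Its cusp subgroups are the maximal virtually $\Z^2$ subgroups, that is, the conjugates of the members of $\cP$. The pair $(G^*,\cP)$ is orientable, and hence so is the manifold. Thus $G\le G^*\le\mathrm{PSL}_2(\mathbb{C})$.
\end{proof}

A free product of Kleinian groups need not be Kleinian when one factor is a lattice. The next lemma excludes such factors.

\begin{lemma}\label{freefactor}
Suppose that $G=G_1*G_2$, where $G_2\ne1$ and the action of $G_1$ satisfies the hypotheses of Theorem~\ref{structure}. Then $\chi(G_1)<0$.
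\end{lemma}
\begin{proof}
Let $Y$ be a model for $G$, and apply Section~\ref{sec:relhyp} to the action of $G_1$ on $Y$. The quotient $Y/G_1$ is infinite because $G_1$ has infinite index in $G$. So $\cE_n\neq\varnothing$. Since $2\chi(G_1)=\sum_{H\in\cH_n}\chi(H)$, it suffices to find a deep component that is not toral.

Suppose that all deep components are toral. A geodesic ray either meets $K$ infinitely often or eventually stays in one deep component. By Lemma~\ref{toral}(1), every point of $S^2$ is therefore either conical for $G_1$ or of the form $\xi_C$.

Take $C\in\cE_n$ and $g\in G_2\setminus\{1\}$. By Lemma~\ref{tukia}(3), the point $g\xi_C$ is not conical for $G$. So $g\xi_C=\xi_{C'}$ for some $C'\in\cE_n$. The stabilizer of this point in $G$ acts properly on the complementary plane, and its subgroups $gH_Cg^{-1}$ and $H_{C'}$ both act cocompactly. They therefore have finite index in the stabilizer, and their intersection is infinite. This contradicts $gG_1g^{-1}\cap G_1=1$.
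\end{proof}

We can now prove Theorem~\ref{main} under a weaker finiteness assumption.

\begin{theorem}\label{mainFP}
If $G$ is of type $\FP_2$ over $\Q$, then $G$ is isomorphic to a Kleinian group.
\end{theorem}
\begin{proof}
By the theorems of Grushko and Stallings, $G=G_1*\dots*G_k$, where each $G_i$ is infinite cyclic or one-ended. Each $G_i$ is a retract of $G$, so it is of type $\FP_2$ over $\Q$.

If $G_i$ is elementary, then by Lemma~\ref{tukia} it is cyclic or acts freely and properly on a plane. It is thus a finitely generated free group or a closed orientable surface group. In either case, it is isomorphic to a Kleinian group with non-empty domain of discontinuity.

If $G_i$ is non-elementary, then it is isomorphic to a Kleinian group by Lemma~\ref{oneended}. This completes the proof when $k\le1$. If $k\ge2$, then $\chi(G_i)<0$ by Lemma~\ref{freefactor}. Thurston's hyperbolization theorem for Haken manifolds, applied to a compact core, shows that $G_i$ is isomorphic to a geometrically finite Kleinian group; see \cite{Kap01}. Lattices have Euler characteristic zero, so this group has non-empty domain of discontinuity.

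By the Klein combination theorem, a free product of finitely many Kleinian groups with non-empty domains of discontinuity is isomorphic to a Kleinian group.
\end{proof}

\section{Finitely Generated Groups}\label{sec:fg}
It remains to see when finite generation implies $\FP_2$. We use the second isomorphism of Proposition~\ref{duality} to bound second homology by first cohomology. The passage from this bound to $\FP_2$ follows \cite{JZL25}.

\begin{proposition}\label{division}
Suppose that $G$ is finitely generated and that $\Q G$ embeds in a division ring $\cD$. Then $G$ is of type $\FP_2$ over $\Q$.
\end{proposition}
\begin{proof}
We may assume that $G$ and $Y/G$ are infinite. Let $G$ have $r$ generators, and let it act on $\cD$ by $g\cdot x=xg^{-1}$. All dimensions below are dimensions of left $\cD$-vector spaces.

The complex $\cD\otimes_{\Q G}D$ consists of the equivariant $\cD$-valued cochains on $Y$ that are supported at bounded depth. The complex of all equivariant cochains computes $H^*(G;\cD)$. We claim that the inclusion is injective on $H^1$.

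Let $f$ be an equivariant $0$-cochain whose coboundary is supported at bounded depth. For large $n$, it is constant on each component $C$ of $U_n$. If $C$ is deep, then by Lemma~\ref{components}(4) its value $x$ on $C$ satisfies $x(g-1)=0$ for some $g\ne1$. So $x=0$. By Lemma~\ref{components}(1), $f$ is supported at bounded depth, which proves the claim.

By Propositions~\ref{finitecd} and~\ref{duality}, we conclude that
$$\dim H_2(G;\cD)\le\dim H^1(G;\cD)\le r .$$
Consider the exact sequence $0\to P\to(\Q G)^r\to\Q G\to\Q\to0$. The module $P$ is projective because $\cd_\Q G\le2$. The kernel of $\cD\otimes_{\Q G}P\to\cD^r$ is $H_2(G;\cD)$. Hence $\cD\otimes_{\Q G}P$ is finite-dimensional.

Write $P$ as a direct summand of a free module $F$. The finite-dimensional subspace $\cD\otimes_{\Q G}P$ of $\cD\otimes_{\Q G}F$ involves only finitely many basis vectors of $F$. Since $\Q G\to\cD$ is injective, $P$ lies in the submodule $F'$ spanned by those vectors. The projection $F\to P$ maps $F'$ onto $P$, so $P$ is finitely generated.
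\end{proof}

\subsection{Proof of Theorem~\ref{equivalences}}
The implication $(1)\implies(2)$ is Scott's theorem \cite{Sco73}, and $(2)\implies(3)$ is immediate. The implication $(3)\implies(1)$ is Theorem~\ref{mainFP}. Also, $(1)\implies(4)$ holds because $\mathrm{PSL}_2(\mathbb{C})$ is linear.

\medskip
\noindent\textit{(1)$\implies$(5).}
If $G$ is not cocompact, then each non-trivial finitely generated subgroup is the fundamental group of a compact orientable $3$-manifold with a boundary component of positive genus. Such a group maps onto $\Z$. If $G$ is cocompact, then it is virtually an extension of $\Z$ by a surface group \cite{Ago13}, and such an extension is locally indicable.

\medskip
\noindent\textit{(4)$\implies$(3) and (5)$\implies$(3).}
Type $\FP_2$ passes to finite extensions. By Proposition~\ref{division}, it suffices to find a finite-index subgroup whose rational group algebra embeds in a division ring. The rational group algebra of every locally indicable group embeds in a division ring \cite{JZLA20}, which settles case (5).

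In case (4), Cassels's embedding theorem \cite{Cas76} places $G$ in $\mathrm{GL}_m(\Z_p)$ for some odd prime $p$. A finite-index subgroup of $G$ lies in the first congruence subgroup $U$, which is a uniform pro-$p$ group. The completed group algebra $\Z_p[[U]]$ is a Noetherian domain \cite[Corollary~7.25]{DDMS99}, and its division ring of fractions contains $\Q U$. \qed

\subsection{Proof of Corollary~\ref{virtual}}
Homeomorphisms of the Sierpi\'nski carpet permute its peripheral circles. By Moore's theorem, collapsing each of these circles to a point gives a $2$-sphere, and the induced action is again a convergence action. So we may assume that $G$ acts on $S^2$. In the linear case, $G$ is virtually torsion-free by Selberg's lemma. In both cases, Theorem~\ref{equivalences} applies to a torsion-free orientation-preserving subgroup of finite index. \qed

\begin{thebibliography}{DDMS99}
\small
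\bibitem[Ago13]{Ago13} I.~Agol, \emph{The virtual Haken conjecture}, Doc. Math. \textbf{18} (2013).
\bibitem[Bes96]{Bes96} M.~Bestvina, \emph{Local homology properties of boundaries of groups}, Michigan Math. J. \textbf{43} (1996).
\bibitem[BM91]{BM91} M.~Bestvina and G.~Mess, \emph{The boundary of negatively curved groups}, J. Amer. Math. Soc. \textbf{4} (1991).
\bibitem[BE78]{BE78} R.~Bieri and B.~Eckmann, \emph{Relative homology and Poincar\'e duality for group pairs}, J. Pure Appl. Algebra \textbf{13} (1978).
\bibitem[Bow98]{Bow98} B.~Bowditch, \emph{A topological characterisation of hyperbolic groups}, J. Amer. Math. Soc. \textbf{11} (1998).
\bibitem[Bow04]{Bow04} B.~Bowditch, \emph{Planar groups and the Seifert conjecture}, J. Reine Angew. Math. \textbf{576} (2004).
\bibitem[Bow12]{Bow12} B.~Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. \textbf{22} (2012).
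\bibitem[BH99]{BH99} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem[Cas76]{Cas76} J.~W.~S.~Cassels, \emph{An embedding theorem for fields}, Bull. Austral. Math. Soc. \textbf{14} (1976).
\bibitem[CJ94]{CJ94} A.~Casson and D.~Jungreis, \emph{Convergence groups and Seifert fibered $3$-manifolds}, Invent. Math. \textbf{118} (1994).
\bibitem[Dah03a]{Dah03a} F.~Dahmani, \emph{Classifying spaces and boundaries for relatively hyperbolic groups}, Proc. London Math. Soc. \textbf{86} (2003).
\bibitem[Dah03b]{Dah03b} F.~Dahmani, \emph{Combination of convergence groups}, Geom. Topol. \textbf{7} (2003).
\bibitem[DZ26]{DZ26} L.~Ding and A.~Zalloum, \emph{Recognizing convergence actions as proper isometric actions on hyperbolic spaces}, arXiv:2610.36211.
\bibitem[DDMS99]{DDMS99} J.~Dixon, M.~du~Sautoy, A.~Mann and D.~Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge Univ. Press, 1999.
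\bibitem[DS05]{DS05} C.~Dru\c{t}u and M.~Sapir, \emph{Tree-graded spaces and asymptotic cones of groups}, Topology \textbf{44} (2005).
\bibitem[EM82]{EM82} B.~Eckmann and H.~M\"uller, \emph{Plane motion groups and virtual Poincar\'e duality of dimension two}, Invent. Math. \textbf{69} (1982).
\bibitem[Gab92]{Gab92} D.~Gabai, \emph{Convergence groups are Fuchsian groups}, Ann. of Math. \textbf{136} (1992).
\bibitem[GM87]{GM87} F.~Gehring and G.~Martin, \emph{Discrete quasiconformal groups I}, Proc. London Math. Soc. \textbf{55} (1987).
\bibitem[Ger96]{Ger96} S.~Gersten, \emph{Subgroups of word hyperbolic groups in dimension $2$}, J. London Math. Soc. \textbf{54} (1996).
\bibitem[Gro87]{Gro87} M.~Gromov, \emph{Hyperbolic groups}, Essays in group theory, Springer, 1987.
\bibitem[GMS19]{GMS19} D.~Groves, J.~Manning and A.~Sisto, \emph{Boundaries of Dehn fillings}, Geom. Topol. \textbf{23} (2019).
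\bibitem[Ha\"i15]{Hai15} P.~Ha\"issinsky, \emph{Hyperbolic groups with planar boundaries}, Invent. Math. \textbf{201} (2015).
\bibitem[HW24]{HW24} G.~C.~Hruska and G.~Walsh, \emph{Relatively hyperbolic groups with planar boundaries}, arXiv:2405.20428.
\bibitem[JZL25]{JZL25} A.~Jaikin-Zapirain and M.~Linton, \emph{On the coherence of one-relator groups and their group algebras}, Ann. of Math. \textbf{201} (2025).
\bibitem[JZLA20]{JZLA20} A.~Jaikin-Zapirain and D.~L\'opez-\'Alvarez, \emph{The strong Atiyah and L\"uck approximation conjectures for one-relator groups}, Math. Ann. \textbf{376} (2020).
\bibitem[Kap01]{Kap01} M.~Kapovich, \emph{Hyperbolic manifolds and discrete groups}, Birkh\"auser, 2001.
\bibitem[KK00]{KK00} M.~Kapovich and B.~Kleiner, \emph{Hyperbolic groups with low-dimensional boundary}, Ann. Sci. \'Ecole Norm. Sup. \textbf{33} (2000).
\bibitem[KK05]{KK05} M.~Kapovich and B.~Kleiner, \emph{Coarse Alexander duality and duality groups}, J. Differential Geom. \textbf{69} (2005).
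\bibitem[MW20]{MW20} J.~Manning and O.~Wang, \emph{Cohomology and the Bowditch boundary}, Michigan Math. J. \textbf{69} (2020).
\bibitem[Mar13]{Mar13} V.~Markovic, \emph{Criterion for Cannon's conjecture}, Geom. Funct. Anal. \textbf{23} (2013).
\bibitem[MS89]{MS89} G.~Martin and R.~Skora, \emph{Group actions of the $2$-sphere}, Amer. J. Math. \textbf{111} (1989).
\bibitem[MP16]{MP16} E.~Mart\'inez-Pedroza, \emph{A note on fine graphs and homological isoperimetric inequalities}, Canad. Math. Bull. \textbf{59} (2016); arXiv:1501.01259.
\bibitem[OAI26]{OAI26} OpenAI, \emph{A modulus proof of Cannon's conjecture}, preprint, September 2026, github.com/openai/math.
\bibitem[PZ96]{PZ96} L.~Paoluzzi and B.~Zimmermann, \emph{On a class of hyperbolic $3$-manifolds and groups with one defining relation}, Geom. Dedicata \textbf{60} (1996).
\bibitem[Sco73]{Sco73} G.~P.~Scott, \emph{Finitely generated $3$-manifold groups are finitely presented}, J. London Math. Soc. \textbf{6} (1973).
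\bibitem[TW20]{TW20} B.~Tshishiku and G.~Walsh, \emph{On groups with $S^2$ Bowditch boundary}, arXiv:1710.09018.
\bibitem[Tuk88]{Tuk88} P.~Tukia, \emph{Homeomorphic conjugates of Fuchsian groups}, J. Reine Angew. Math. \textbf{391} (1988).
\bibitem[Tuk94]{Tuk94} P.~Tukia, \emph{Convergence groups and Gromov's metric hyperbolic spaces}, New Zealand J. Math. \textbf{23} (1994).
\bibitem[Tuk98]{Tuk98} P.~Tukia, \emph{Conical limit points and uniform convergence groups}, J. Reine Angew. Math. \textbf{501} (1998).
\bibitem[Yam04]{Yam04} A.~Yaman, \emph{A topological characterisation of relatively hyperbolic groups}, J. Reine Angew. Math. \textbf{566} (2004).
\bibitem[Yan26]{Yan26} C.~Yang, \emph{Topological characterizations of geometrically infinite convergence group actions and orbit uniform metrics}, arXiv:2608.05311.
\bibitem[YY26]{YY26} C.~Yang and W.~Yang, \emph{Two characterizations of geometrically infinite actions on Gromov hyperbolic spaces}, arXiv:2602.19529.
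\end{thebibliography}

\end{document}
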